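\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\MU}{\mathit{MU}}
\newcommand{\BP}{\mathit{BP}}
\newcommand{\BU}{\mathit{BU}}
\newcommand{\SU}{\mathit{SU}}
\newcommand{\BSU}{\mathit{BSU}}
\newcommand{\MUR}{\MU_{\mathbb R}}
\newcommand{\BPR}{\BP_{\mathbb R}}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tor}{Tor}

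\title[The multiplication on complex and Real $\BP$]{Topological Andr\'e-Quillen cohomology and\\ the multiplication on complex and Real $\BP$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Brown-Peterson spectrum is an $E_5$-algebra over complex bordism at every prime. We then carry out the same obstruction theory equivariantly and make the Real Brown-Peterson spectrum an $E_{2+3\sigma}$-algebra over Real bordism. At the prime $2$, no algebra structure over bordism can be more commutative than these.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
The product on complex bordism is commutative up to all higher coherences: $\MU$ is an $E_\infty$-ring spectrum. For computations one usually localizes at a prime $p$ and passes to the much smaller Brown-Peterson summand $\BP$. Quillen's construction of this summand only provides a product up to homotopy, and the problem of how much coherence $\BP$ really has goes back to May \cite{may}. The possible answers are indexed by the little disks operads $E_n$. Each further value of $n$ has concrete consequences: the modules over an $E_n$-ring form an $E_{n-1}$-monoidal category, and its topological Hochschild homology and algebraic $K$-theory are $E_{n-1}$-rings.

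The problem has an equivariant counterpart. Complex conjugation refines $\MU$ to a genuine $C_2$-spectrum $\MUR$, whose commutative multiplication and norms are the starting point of the work of Hill, Hopkins, and Ravenel \cite{hhr}. At the prime $2$ it has a summand $\BPR$. The possible multiplications on $\BPR$ are indexed by the operads $E_V$ of little disks in representations $V$ of $C_2$.

\subsection*{Obstruction theory and the multiplication on $\BP$}
Basterra and Mandell \cite{bm-bp} made $\BP$ an $E_4$-ring by lifting its $k$-invariants to topological Andr\'e-Quillen cohomology. Their $E_4$-map $\MU\to\BP$ also makes $\BP$ an $E_3$-algebra over $\MU$. In the other direction, Lawson \cite{lawson} showed that $\BP$ is not $E_{12}$ at $p=2$, and Senger \cite{senger} showed that it is not $E_{2(p^2+2)}$ at odd primes. As far as we know, neither of the two lower bounds has been improved. We prove:

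\begin{introthm}[see Theorem~\ref{thm:bp}]\label{intro:bp}
At every prime $p$, the spectrum $\BP$ admits the structure of an $E_5$-$\MU_{(p)}$-algebra. In particular, it is an $E_5$-ring.
\end{introthm}

Together with a computation of Lawson, this settles the question for algebra structures at the prime $2$:

\begin{introthm}[see Theorem~\ref{thm:sharp}]\label{intro:sharp}
At $p=2$, the ring spectrum $\BP$ admits the structure of an $E_n$-$\MU_{(2)}$-algebra if and only if $n\le5$.
\end{introthm}

We do not determine the largest $n$ for which $\BP$ is merely an $E_n$-ring; at $p=2$ it now lies between $5$ and $11$. Nor do we claim that Theorem~\ref{intro:bp} is optimal at odd primes.

\subsection*{Equivariant obstruction theory and Real bordism}
Lenz and Stahlhauer \cite{ls} developed topological Andr\'e-Quillen cohomology and Postnikov towers for equivariant and global commutative ring spectra. Their aim was an obstruction theory that can produce structured multiplications, with the theorem of Basterra and Mandell as one of the models. Our third result is an equivariant application of this kind. It needs a variant of the theory in which commutative rings are replaced by $E_V$-algebras and the Postnikov tower by the slice tower. Write $\sigma$ for the sign representation of $C_2$ and $\rho=1+\sigma$ for the regular one.

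\begin{introthm}[see Theorem~\ref{thm:real}]\label{intro:real}
The Real Brown-Peterson spectrum $\BPR$ admits the structure of an $E_{2\rho+\sigma}$-algebra over $2$-local $\MUR$. It admits no such $E_W$-algebra structure with $\dim W\ge6$.
\end{introthm}

The best previous result we are aware of is the $E_\rho$-ring structure of Quinn and Zhu \cite{qz}. Since $2\rho+\sigma$ contains a trivial plane, Theorem~\ref{intro:real} also makes $N_{C_2}^G\BPR$ an $E_2$-algebra over $N_{C_2}^G\MUR$ for every finite group $G\supset C_2$.

\subsection*{Bott periodicity and iterated bar constructions}
The obstructions to an $E_n$-structure are governed by an $n$-fold bar construction, and they vanish if the latter is concentrated in even degrees. Relative to $\MU$, the input is an exterior algebra on classes of odd degree. The bar construction turns exterior algebras into even ones, and it turns even \emph{polynomial} algebras into exterior ones. So whenever one of the even algebras can be shown to be polynomial, we gain two levels of commutativity.

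We show that this happens twice. For this we map the first three bar constructions to the homology of the terms in the Bott sequence $\BU,\SU,\BSU$ of deloopings of the unitary group $U$. The first bar construction turns out to be a tensor factor of $H_*(\BU)$. This forces the third one to embed into $H_*(\BSU)$, where every Hopf subalgebra is polynomial.

\subsection*{Related work}
The method of lifting the Postnikov tower, with obstruction groups computed by iterated bar constructions, is that of Basterra and Mandell \cite{bm-en,bm-bp}, who build on unpublished work of Kriz. Hahn and Wilson \cite{hw} introduced the idea of working relative to $\MU$ and deducing evenness from the polynomiality of a relative Hochschild homology. They used it to make forms of $\BP\langle n\rangle$ into $E_3$-algebras, and the first of our two polynomiality statements is a close relative of theirs. What is new here is the second one, together with the comparison to $U$ that proves it. The argument does not apply to $\BP\langle n\rangle$, because the classes $v_j$ that one would have to kill are invisible in $H_*(U)$.

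Quinn and Zhu \cite{qz} use a different method: they refine the Real Quillen idempotent by means of equivariant Thom spectra.

\subsection*{Outline}
Section~\ref{sec:reminder} recalls what we need about $E_n$-algebras and bordism. In Section~\ref{sec:postnikov} we lift the Postnikov tower of $\BP$ and prove Theorems~\ref{intro:bp} and~\ref{intro:sharp}. In Section~\ref{sec:real} we lift the slice tower of $\BPR$ and prove Theorem~\ref{intro:real}. Both constructions rest on a computation of iterated bar constructions, which occupies Section~\ref{sec:bar}.

\section{A reminder on bar constructions and bordism}\label{sec:reminder}
Throughout, we fix a prime $p$ and localize everything at $p$; in particular, $\MU$ stands for $\MU_{(p)}$. We write $\otimes$ for the smash product and identify rings and modules with their Eilenberg-MacLane spectra. Homology has coefficients in $\Fp$.

\subsection{Topological Andr\'e-Quillen cohomology of $E_n$-algebras}
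Let $k$ be $\Zp$ or $\Fp$, and let $X$ be an augmented $E_n$-$k$-algebra with augmentation ideal $\ol X$. We call $X$ \emph{connected} if $\ol X$ is $1$-connective.

The bar construction $BX=k\otimes_Xk$ is an augmented $E_{n-1}$-algebra, and it commutes with base change in $k$. The inclusion of the $1$-skeleton is the \emph{suspension} $s\colon\Sigma\ol X\to\ol{BX}$. For $k=\Fp$, the groups $\pi_*BX$ form a coalgebra. It is a bialgebra if $n\ge2$, and a commutative one if $n\ge3$. The suspension kills decomposables and takes values in primitives. If $Y$ is a connected infinite loop space, then $B(k[Y])\simeq k[BY]$, where $k[Y]=k\otimes\Sigma^\infty_+Y$.

\begin{thm}\label{thm:taq}
The functor $Q=\Sigma^{-n}\ol{B^n(-)}$ from augmented $E_n$-$k$-algebras to $k$-modules is left adjoint to the trivial square-zero extension $M\mapsto k\oplus M$. On augmentation ideals, the unit is given by $s^n$.
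\end{thm}
\begin{proof}
See \cite{bm-en} or \cite{francis}. For connected algebras, the proof of Proposition~\ref{prop:real-taq} below with the group action deleted also gives everything we use.
\end{proof}

Thus $Q(X)$ corepresents topological Andr\'e-Quillen cohomology, whose classes parametrize extensions as follows.

\begin{constr}\label{constr:extension}
Let $C$ be a connective $E_5$-$\MU$-algebra with homotopy in even degrees, together with an algebra map $C\to\Zp$ that is an isomorphism on $\pi_0$. Then $X_k(C)=k\otimes_{\MU}C$ is a connected augmented $E_5$-$k$-algebra. For even $d$, the connecting map identifies $\pi_{d+1}(C/\MU)$ with the kernel of the unit in degree $d$. This yields a homomorphism
\[
h\colon\ker(\pi_d\MU\to\pi_dC)\longrightarrow\pi_{d+1}\ol{X_k(C)}.
\]

Assume now that $\pi_tC=0$ for $t\ge d$. Let $A$ be a discrete $\Zp$-module and let $\kappa\colon Q(X_{\Zp}(C))\to\Sigma^{d+1}A$ be a map of $\Zp$-modules. By adjunction, $\kappa$ defines a map of $E_5$-$\MU$-algebras $C\to\Zp\oplus\Sigma^{d+1}A$. We let $C[\kappa]$ be its pullback along the unit $\Zp\to\Zp\oplus\Sigma^{d+1}A$. The map $C[\kappa]\to C$ has fiber $\Sigma^dA$. Comparing long exact sequences shows that the unit of $C[\kappa]$ is given in degree $d$ by
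\begin{equation}\label{eq:unit}
\pm\kappa_*s^5h\colon\pi_d\MU\longrightarrow A=\pi_dC[\kappa].
\end{equation}
\end{constr}

\subsection{Complex bordism}
We have $\pi_*\MU=\Zp[x_1,x_2,\dots]$ with $|x_i|=2i$, and $\pi_*\BP=\Zp[v_1,v_2,\dots]$. Let $\iota\colon\BP\to\MU$ be Quillen's map of homotopy ring spectra. We always choose the generators so that $x_{p^j-1}=\iota(v_j)$. The remaining ones are indexed by
\[
J=\{i\ge1: i+1\text{ is not a power of }p\}.
\]
By the theorem of Milnor and Novikov, the Hurewicz image of $x_i$ in $H_*(\MU)$ is indecomposable if and only if $i\in J$. For all of this, see \cite[Chapters~3 and~4]{ravenel}. The Thom isomorphism is an equivalence $\Fp\otimes\MU\simeq\Fp[\BU]$ of augmented $E_\infty$-$\Fp$-algebras \cite[Chapter~IX]{lms}.

\subsection{The unitary group and its deloopings}
By Bott periodicity, the first three connected deloopings of the infinite loop space $U$ are $\BU$, $\SU$, and $\BSU$. The inclusion $\SU\to U$ is an infinite loop map. The rings $H_*(U)$ and $H_*(\SU)$ are exterior on one generator in each odd degree $\ge1$ and $\ge3$, respectively, and the first contains the second. The rings $H_*(\BU)$ and $H_*(\BSU)$ are polynomial on generators of even degree. We need two further classical facts.

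\begin{prop}\label{prop:hopf}
\begin{enumerate}
\item There is a quotient Hopf algebra $H_*(\BU)\to L$ that is polynomial on one generator of degree $2i+2$ for each $i\in J$. The quotient map is injective on primitives in these degrees.
\item Every Hopf subalgebra of $H_*(\BSU)$ is a polynomial algebra.
\end{enumerate}
\end{prop}
\begin{proof}
By Husemoller \cite{husemoller}, $H_*(\BU)$ is a tensor product of Hopf algebras $W_m$, indexed by the positive integers $m$ prime to $p$. Here $W_m$ is polynomial on one generator in each degree $2mp^j$, $j\ge0$, and its primitives lie in the same degrees. We take $L=\bigotimes_{m>1}W_m$.

By Borel's theorem \cite[Theorem~7.11]{mm}, a connected commutative Hopf algebra of finite type over $\Fp$ is a tensor product of algebras on one generator. A Hopf subalgebra of $H_*(\BSU)$ has no nilpotent elements, so all of these factors are polynomial.
\end{proof}

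\section{The Postnikov tower of \texorpdfstring{$\BP$}{BP}}\label{sec:postnikov}
In this section we prove:

\begin{thm}\label{thm:bp}
There is an $E_5$-$\MU$-algebra $C$ for which the composite of $\iota\colon\BP\to\MU$ with the unit $\MU\to C$ is an equivalence of homotopy ring spectra.
\end{thm}

\subsection{Standard algebras}
We first isolate the computation on which everything depends. We say that a graded algebra is exterior, or polynomial, \emph{through degree $m$} if it becomes isomorphic to such an algebra after dividing out the elements of degree $>m$ on both sides. Exterior generators always have odd degree and polynomial generators have even degree.

\begin{defi}
Let $d>0$ be even. A \emph{$d$-standard algebra} consists of a map $f\colon X\to\Fp[U]$ of connected augmented $E_5$-$\Fp$-algebras of finite type and a subspace $D\subset\pi_{d+1}X$, subject to the following conditions:
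\begin{enumerate}
\item Through degree $d+2$, the algebra $\pi_*X$ is exterior on a basis of $D$ together with one class $e_i$ of degree $2i+1$ for each $i\in J$ with $2i\le d$.
\item Each $f_*(e_i)$ is indecomposable, and $f_*(D)=0$.
\end{enumerate}
\end{defi}

\begin{thm}\label{thm:bar}
Let $X$ be a $d$-standard algebra. Then:
\begin{enumerate}
\item $\pi_*BX$ is polynomial through degree $d+3$.
\item $\pi_*B^3X$ is polynomial through degree $d+5$.
\item $\pi_{d+7}B^5X=0$, and $s^5\colon D\to\pi_{d+6}B^5X$ is injective.
\end{enumerate}
\end{thm}

We postpone the proof to Section~\ref{sec:bar} and first explain how the theorem is used.

\subsection{Lifting the $k$-invariants}
\begin{defi}
Let $w\ge1$. A \emph{$w$-stage} is an $E_5$-$\MU$-algebra $C$ over $\Zp$ such that the composite $\BP\to\MU\to C$ exhibits $C$ as the Postnikov section $\tau_{<2w}\BP$.
\end{defi}

For example, $\Zp$ is a $1$-stage.

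\begin{lemma}\label{lemma:standard}
Let $C$ be a $w$-stage and $d=2w$. Then $X=X_{\Fp}(C)$ is $d$-standard, in such a way that $h\iota$ induces an isomorphism $\pi_d\BP/p\cong D$.
\end{lemma}
\begin{proof}
Let $i\in J$ with $i<w$. Subtracting a polynomial in the $\iota(v_j)$ from $x_i$, we may assume that $x_i$ maps to zero in $\pi_*C$. The polynomial is decomposable because $i\in J$, so $x_i$ is still a generator. We set $e_i=h(x_i)$ for $i\in J$ with $i\le w$, and we let $D$ be the image of $h\iota$ in degree $d+1$.

We define $f$ as the composite
\[
X=\Fp\otimes_{\MU}C\longrightarrow\Fp\otimes_{\Fp\otimes\MU}\Fp\simeq B(\Fp[\BU])\simeq\Fp[\SU]\longrightarrow\Fp[U].
\]
By naturality of connecting maps, $f_*h(y)$ is the suspension of the Hurewicz image of $y$. The suspension identifies the indecomposables of $H_*(\BU)$ with those of $H_*(\SU)$. By the theorem of Milnor and Novikov, $f_*(e_i)$ is therefore indecomposable and $f_*(D)=0$. In particular, the square-free monomials in the $e_i$ have linearly independent images in $H_*(U)$.

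It remains to compute $\pi_*X$. Let $M$ be the tensor product over $\MU$ of the modules $\MU/x_i$ for $i\in J$, $i<w$. The unit of $C$ extends over each $\MU/x_i$, and multiplying these extensions gives a map $M\to C$. Since $\pi_*M$ is the quotient of $\pi_*\MU$ by these $x_i$, this map exhibits $C$ as $\tau_{<d}M$. Its fiber $F$ is $d$-connective and has $\pi_{d+1}F=0$. Moreover, $\pi_dF=\pi_dM$ is free. It has a basis consisting of the monomials of degree $d$ in the $\iota(v_j)$, together with $x_w$ if $w\in J$.

This basis defines a map from a free $\MU$-module to $F$ whose cofiber is $(d+2)$-connective. Hence $\Fp\otimes_{\MU}F$ is $d$-connective, with $\pi_d$ equal to $\pi_dM/p$ and with $\pi_{d+1}=0$. Now consider the long exact sequence of
\[
\Fp\otimes_{\MU}F\longrightarrow\Fp\otimes_{\MU}M\longrightarrow X.
\]
The homotopy of the middle term has a basis which maps, up to sign, to the square-free monomials in the $e_i$ with $i<w$. The boundary map $\pi_{d+1}X\to\pi_dM/p$ sends $h(y)$ to $\pm y$ for every $y\in\pi_d\MU$.

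It follows that $h\iota$ identifies $\pi_d\BP/p$ with $D$. It also follows that through degree $d+2$, a basis of $\pi_*X$ is given by a basis of $D$ together with the square-free monomials in the $e_i$ with $i\le w$. Finally, $f_*$ is injective in even degrees $\le d+2$, so the $e_i$ square to zero in this range.
\end{proof}

\begin{cor}\label{cor:split}
Let $C$ be a $w$-stage and $d=2w$. Then
\[
s^5h\iota\colon\pi_d\BP\longrightarrow\pi_{d+6}B^5X_{\Zp}(C)
\]
admits a retraction.
\end{cor}
\begin{proof}
The $\Zp$-module $Y=B^5X_{\Zp}(C)$ has finitely generated homotopy groups, and $Y/p\simeq B^5X_{\Fp}(C)$. By Lemma~\ref{lemma:standard} and Theorem~\ref{thm:bar}(3), we have $\pi_{d+7}(Y/p)=0$. So $\pi_{d+6}Y$ has no $p$-torsion and is free. By the same two results, the map in question is injective modulo $p$. A map of finitely generated free $\Zp$-modules that is injective modulo $p$ splits.
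\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bp}]
Let $C_w$ be a $w$-stage and $d=2w$. Choose a retraction $r$ as in the corollary. By the universal coefficient theorem, $r$ is induced by a map
\[
\kappa\colon Q(X_{\Zp}(C_w))\longrightarrow\Sigma^{d+1}\pi_d\BP.
\]
By \eqref{eq:unit}, the composite $\BP\to\MU\to C_w[\kappa]$ induces $\pm\mathrm{id}$ on $\pi_d$. So $C_{w+1}=C_w[\kappa]$ is a $(w+1)$-stage.

Starting from $C_1=\Zp$, we get a tower of $E_5$-$\MU$-algebras. Let $C$ be its limit. Then $\BP\to\MU\to C$ is a map of homotopy ring spectra and an isomorphism on homotopy groups.
\end{proof}

\subsection{Optimality at the prime $2$}
\begin{thm}\label{thm:sharp}
Let $p=2$. There is no $E_6$-$\MU$-algebra whose underlying homotopy ring spectrum is $\BP$.
\end{thm}

The substance of this is a computation of Lawson. Write $\bar e_i\in\pi_{2i+1}(\mathbb F_2\otimes_{\MU}\mathbb F_2)$ for the suspension of $x_i$. This class does not change if we alter $x_i$ by decomposables. Then \cite[\S4.4]{lawson} shows that the Dyer-Lashof operation $Q^{10}$ sends $\bar e_2$ to $\bar e_7$ modulo decomposables. In particular, $Q^{10}\bar e_2$ is indecomposable.

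\begin{proof}
Let $C$ be such an algebra. Its unit is a complex orientation of $\BP$. Since $v_j$ is invariant modulo $(2,v_1,\dots,v_{j-1})$ under changes of orientation, the $x_{2^j-1}$ map to polynomial generators of $\pi_*C$. As in the proof of Lemma~\ref{lemma:standard}, we may then assume that the $x_i$ with $i\in J$ map to zero, and $C$ is the quotient of $\MU$ by these elements. So $\pi_*(\mathbb F_2\otimes_{\MU}C)$ is spanned by monomials in the classes $e_i=h(x_i)$, $i\in J$. Since $7\notin J$, all of its elements of degree $15$ are decomposable.

The truncation $C\to\mathbb F_2$ induces an $E_6$-map $\mathbb F_2\otimes_{\MU}C\to\mathbb F_2\otimes_{\MU}\mathbb F_2$ sending $e_2$ to $\bar e_2$. On classes of degree $5$, the operation $Q^{10}=Q_5$ is defined and natural for $E_6$-algebras. Hence $Q^{10}\bar e_2$ is the image of a class of degree $15$ and thus decomposable, a contradiction.
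\end{proof}

\section{The slice tower of \texorpdfstring{$\BPR$}{Real BP}}\label{sec:real}
We now take $p=2$ and work with genuine $C_2$-spectra. Set $V=2\rho+\sigma$, and let $\iota\colon\BPR\to\MUR$ be the Real refinement of Quillen's map \cite{araki,hk}.

\begin{thm}\label{thm:real}
There is an $E_V$-$\MUR$-algebra $C$ for which the composite $\BPR\to\MUR\to C$ is an equivalence of homotopy ring $C_2$-spectra.
\end{thm}

The second half of Theorem~\ref{intro:real} follows from Theorem~\ref{thm:sharp} by passing to underlying spectra.

We write $H=H\ul{\mathbb Z}_{(2)}$. The map $\MUR\to H$ to the zero slice is a map of commutative $C_2$-ring spectra. Modules over such a ring have a relative tensor product and a relative norm $N$. Following \cite{ns,horev,qz}, one uses these to define $E_W$-algebras for every representation $W$.

We use the regular slice filtration \cite{ullman}. We write $P_nX\to X\to P^{n-1}X$ for the slice cover and slice section, and $X\ge n$ if $P_nX\simeq X$. The condition $X\ge n$ is closed under colimits and extensions, it is additive under tensor products, and $\Sigma^\rho$ raises it by $2$. The norm of an $n$-connective spectrum is $\ge2n$. The odd slices of $\MUR$ vanish, and its $2j$-slice is $\Sigma^{j\rho}H\otimes_{\mathbb Z_{(2)}}\pi_{2j}\MU$; the same holds for $\BPR$ \cite{hk,hhr}.

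\subsection{Real bar constructions}
For an augmented $E_{W+1}$-$H$-algebra $X$, we write $B^1X=H\otimes_XH$. For an augmented $E_{W+\sigma}$-$H$-algebra, we write $B^\sigma X=H\otimes_{NX}X$. This is the realization of the bar complex, with $C_2$ acting by reversing the order of the factors and of the vertices of each simplex. Both constructions preserve tensor products, norms, and sifted colimits, so in both cases the result is an augmented $E_W$-algebra. Both reduce to $B$ on underlying algebras.

The skeletal filtration of $\ol{B^1X}$ has layers $\Sigma^n\ol X^{\otimes n}$, $n\ge1$. Reversal acts on the $n$-simplex modulo its boundary as on the sphere of the representation $r\rho$ if $n=2r$, and of $r\rho+\sigma$ if $n=2r+1$. Writing $\ol X=\Sigma G$ and using $N(\Sigma G)=\Sigma^\rho NG$, we see that the layers of $\ol{B^\sigma X}$ are
\begin{equation}\label{eq:layers}
\Sigma^{2r\rho}(NG)^{\otimes r}\quad(r\ge1)\qquad\text{and}\qquad\Sigma^{(2r+1)\rho}(NG)^{\otimes r}\otimes G\quad(r\ge0).
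\end{equation}
In both cases, the inclusion of the first layer is a suspension map $s$. For an augmented $E_V$-algebra $X$ we set
\[
B^VX=B^\sigma B^1B^\sigma B^1B^\sigma X,
\]
which comes with a map $s^5\colon\Sigma^V\ol X\to\ol{B^VX}$. The next result replaces Theorem~\ref{thm:taq}.

\begin{prop}\label{prop:real-taq}
On augmented $E_V$-$H$-algebras with $1$-connective augmentation ideal, the functor $\ol{B^V(-)}$ has a right adjoint $T$, and $\ol{T(M)}\simeq\tau_{\ge1}\Sigma^{-V}M$. The adjoint of a map $\kappa\colon\ol{B^VX}\to M$ is given on augmentation ideals by $\kappa\circ s^5$.
\end{prop}
\begin{proof}
Let $\mathbb P(K)$ be the free algebra on a $1$-connective $H$-module $K$. We claim that $s^5$ restricts to an equivalence $\Sigma^VK\to\ol{B^V\mathbb P(K)}$.

Both sides preserve sifted colimits. So we may assume that $K=H\otimes Y$, where $Y$ is a finite wedge of copies of $S^1$ and $(C_2)_+\wedge S^1$. Call a $C_2$-space connected if both it and its fixed points are. The approximation theorem \cite{rs,gm} says that for connected $Y$ and any $W$, the free $E_W$-space on $Y$ is $\Omega^W\Sigma^WY$. Hence $\mathbb P(K)\simeq H[\Omega^V\Sigma^VY]$, and $\Omega^W\Sigma^VY$ is connected for every $W\subset V$.

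The functor $H[-]$ commutes with both bar constructions. For a connected based $C_2$-space $Z$, evaluation induces natural equivalences $B^1\Omega Z\simeq Z$ and $B^\sigma\Omega^\sigma Z\simeq Z$. The first is classical, and so is the second on underlying spaces. The fixed points of $B^\sigma\Omega^\sigma Z$ are the homotopy orbits of $\Omega Z$ acting on the homotopy fiber of $Z^{C_2}\to Z$, and these recover $Z^{C_2}$. Applying this five times gives $B^V\Omega^V\Sigma^VY\simeq\Sigma^VY$, compatibly with the suspension. This proves the claim.

By the claim, $\ol{B^V(-)}$ preserves finite coproducts of free algebras. It also preserves sifted colimits, and every algebra is a geometric realization of free ones. So it preserves all colimits and has a right adjoint $T$. The remaining statements follow by mapping free algebras into $T(M)$.
\end{proof}

\subsection{Pure modules}
We call an $H$-module \emph{pure} if it is a sum of modules $\Sigma^{j\rho}H$ with $j\ge0$. Since $\pi^{C_2}_{j\rho-1}H=0$ for all $j\in\mathbb Z$, every extension of pure modules splits. The module $\Sigma^{j\rho}H$ is a $2j$-slice, so all slice sections of a pure module are pure.

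We will use filtered objects $F^0\gets F^1\gets\cdots$ and graded objects with the Day convolution tensor product and norm. The functors $F^0$ and $\gr$ preserve both, hence commute with bar constructions. We call a filtered object \emph{slice connective} if $F^j\ge2j$ for all $j$. Such objects are closed under colimits, extensions, tensor products, and norms. On them, $F^0$ has the right adjoint $X\mapsto P_{2*}X$. This right adjoint is therefore lax monoidal, compatibly with norms, and carries algebras to filtered algebras.

\begin{constr}\label{constr:heart}
Let $\mathscr A$ be the category of graded $H$-modules whose weight $j$ part is a sum of copies of $\Sigma^{j\rho}H$ and $(C_2)_+\otimes\Sigma^{2j}H$. It is closed under tensor products, and it contains the norms of the underlying objects of its objects.

Mapping spaces in $\mathscr A$ are discrete, and taking underlying homotopy groups is fully faithful into graded $\mathbb Z_{(2)}$-modules with involution. Indeed, it suffices to check this for the two kinds of summands, where it says that $\ul{\mathbb Z}$ is the fixed point Mackey functor of $\mathbb Z$. Consequently, for $W\supset\rho$, an $E_W$-algebra in $\mathscr A$ is the same as a commutative ring structure on the underlying homotopy groups that is compatible with the involution. The same holds for maps of algebras and for algebras over a commutative algebra in $\mathscr A$. It also holds if we only consider weights $\le m$.

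In particular, the ring $\mathbb Z_{(2)}[y]$, with $y$ of weight $j>0$ and involution $y\mapsto(-1)^jy$, defines an algebra $H[y]=\bigoplus_{r\ge0}\Sigma^{rj\rho}H$ in $\mathscr A$. We call a tensor product of such algebras, with finitely many factors in each weight, a \emph{polynomial algebra in $\mathscr A$}.
\end{constr}

\begin{lemma}\label{lemma:pure}
Let $X$ be a filtered augmented $E_\sigma$-$H$-algebra such that $\Sigma^{-1}\ol X$ is slice connective. Assume that in weights $\le m$, the algebra $\gr X$ is equivalent to $B^1R$ for a polynomial algebra $R$ in $\mathscr A$. Then $P^{2m+3}B^\sigma(F^0X)$ is pure.
\end{lemma}
\begin{proof}
For $y$ of weight $j$, multiplication by $y$ on $H[y]$ has cofiber $H$. So $B^1H[y]$ has augmentation ideal $\Sigma G$ with $G=\Sigma^{j\rho}H$. By \eqref{eq:layers}, $B^\sigma B^1H[y]$ is pure in each weight. The bar constructions preserve tensor products, so the same is true for $B^\sigma B^1R$. The part of $B^\sigma$ in weights $\le m$ only depends on the input in weights $\le m$. Hence $\gr^jB^\sigma X$ is pure for $j\le m$, and so is the extension $F^0B^\sigma X/F^{m+1}B^\sigma X$.

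Again by \eqref{eq:layers}, the filtered module $\Sigma^{-\rho}\ol{B^\sigma X}$ is slice connective. So $F^{m+1}B^\sigma X\ge2m+4$, and this term does not affect $P^{2m+3}$.
\end{proof}

\begin{cor}\label{cor:pure}
Let $Y$ be an augmented $E_\rho$-$H$-algebra such that $P^1Y=H$ and $P^{2m+1}Y$ is pure of finite type. If the underlying homotopy ring of $Y$ is polynomial through degree $2m$, then $P^{2m+3}B^\sigma B^1Y$ is pure.
\end{cor}
\begin{proof}
In weights $\le m$, the algebra $\gr P_{2*}Y$ lies in $\mathscr A$, with the involution acting by $(-1)^j$ in weight $j$. By Construction~\ref{constr:heart}, it agrees with a polynomial algebra in $\mathscr A$ in these weights. The skeletal filtration shows that $\Sigma^{-1}\ol{B^1P_{2*}Y}$ is slice connective. We can thus apply the lemma to $X=B^1P_{2*}Y$.
\end{proof}

\subsection{Lifting the slice $k$-invariants}
A \emph{Real $w$-stage} is an $E_V$-$\MUR$-algebra $C$ over $H$ such that $\BPR\to\MUR\to C$ exhibits $C$ as $P^{2w-1}\BPR$. Its underlying algebra $C^e$ is then a $w$-stage. For example, $H$ is a Real $1$-stage.

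\begin{prop}\label{prop:real-pure}
Let $C$ be a Real $w$-stage and $X=H\otimes_{\MUR}C$. Then $\ol X$ is $1$-connective and $P^{2w+7}B^VX$ is pure.
\end{prop}
\begin{proof}
We filter $X$ as $\tilde X=H\otimes_{P_{2*}\MUR}P_{2*}C$. The unit $\MUR\to C$ is split surjective on slices, so the fiber $I$ of $P_{2*}\MUR\to P_{2*}C$ is slice connective. The augmentation ideal of $\tilde X$ is $H\otimes_{P_{2*}\MUR}\Sigma I$, the suspension of a slice connective module. In particular, $\ol X$ is $1$-connective.

We claim that $\tilde X$ satisfies the remaining hypothesis of Lemma~\ref{lemma:pure} for $m=w$. Both $\gr P_{2*}\MUR$ and $\gr P_{2*}C$ lie in $\mathscr A$. As in the proof of Lemma~\ref{lemma:standard}, choose the $x_i$ with $i\in J$ and $i<w$ in the kernel of the unit, and choose a basis of the weight $w$ part of the quotient of $\pi_*\MU$ by these. Let $R$ be the polynomial algebra in $\mathscr A$ with one generator for each of these elements. By Construction~\ref{constr:heart}, we obtain a map $R\to\gr P_{2*}\MUR$ and a map of algebras
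\[
\gr P_{2*}\MUR\otimes_RH\longrightarrow\gr P_{2*}C.
\]
The source is the totalization of a Koszul complex in $\mathscr A$. In weights $\le w$, the underlying Koszul complex is a free resolution of the free module $\pi_*C^e$, so it is split. Hence the map is an equivalence in these weights, and there $\gr\tilde X\simeq H\otimes_RH=B^1R$. This proves the claim.

So $P^{2w+3}Y_1$ is pure for $Y_1=B^\sigma X$. In particular, the underlying homotopy of $Y_1$ is even and free through degree $2w+3$. Its reduction modulo $2$ is polynomial in this range by Lemma~\ref{lemma:standard} and Theorem~\ref{thm:bar}(1). Lifting generators and applying Nakayama's lemma, we see that it is itself polynomial in this range. By Corollary~\ref{cor:pure} with $m=w+1$, the module $P^{2w+5}Y_2$ is pure for $Y_2=B^\sigma B^1Y_1$.

By the same argument and Theorem~\ref{thm:bar}(2), the underlying homotopy of $Y_2$ is polynomial through degree $2w+5$. Corollary~\ref{cor:pure} with $m=w+2$ now gives the result for $B^VX=B^\sigma B^1Y_2$.
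\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Let $C$ be a Real $w$-stage. Set $X=H\otimes_{\MUR}C$, $d=2w$, and $A=\pi_d\BP$. Choose a retraction $r$ as in Corollary~\ref{cor:split} for the $w$-stage $C^e$. By Proposition~\ref{prop:real-pure}, there is a map of $H$-modules
\[
\kappa\colon\ol{B^VX}\longrightarrow P^{2w+7}\ol{B^VX}\longrightarrow\Sigma^{(w+3)\rho}H\ul A
\]
inducing $r$ on the underlying $\pi_{d+6}$. Now $(w+3)\rho-V=w\rho+1$. So Proposition~\ref{prop:real-taq} turns $\kappa$ into a map of $E_V$-$\MUR$-algebras from $C$ to an augmented $H$-algebra with augmentation ideal $\Sigma^{w\rho+1}H\ul A$. Let $C'$ be its pullback along the unit of this algebra.

The fiber of $C'\to C$ is the $2w$-slice $\Sigma^{w\rho}H\ul A$. As in \eqref{eq:unit}, the map $\BPR\to C'$ induces $\pm\mathrm{id}$ on the underlying $\pi_d$. By Construction~\ref{constr:heart} it is therefore an equivalence on $2w$-slices, so $C'$ is a Real $(w+1)$-stage.

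Starting from $H$, we obtain a tower of $E_V$-$\MUR$-algebras that refines the slice tower of $\BPR$. Its limit is the desired algebra.
\end{proof}

\section{Iterated bar constructions over the unitary group}\label{sec:bar}
It remains to prove Theorem~\ref{thm:bar}. All algebras in this section are connected augmented $\Fp$-algebras of finite type.

\subsection{A single bar construction}
\begin{lemma}\label{lemma:bar}
\begin{enumerate}
\item Let $X$ be an $E_1$-algebra such that $\pi_*X$ is exterior on a graded vector space $E$ through degree $m$. Then the following holds through degree $m+1$. The map $s$ is injective on $E$, the space $sE$ is the space of primitives of $\pi_*BX$, and $\pi_*BX$ has the same dimensions as the polynomial algebra on $sE$. In particular, it is even.
\item Let $X$ be an $E_2$-algebra such that $\pi_*X$ is polynomial on $E$ through degree $m$. Then through degree $m+1$, the map $s$ is injective on $E$ and $\pi_*BX$ is exterior on $sE$.
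\end{enumerate}
\end{lemma}
\begin{proof}
Consider the bar spectral sequence
\[
E^2_{r,t}=\Tor^{\pi_*X}_{r,t}(\Fp,\Fp)\Longrightarrow\pi_{r+t}BX.
\]
It is a spectral sequence of coalgebras, and of algebras if $X$ is $E_2$. In positive degrees, filtration $1$ of the abutment is the image of $s$. All classes of total degree $\le m+1$ have $t\le m$. So do the sources of all differentials into this range, because these have $r\ge2$. For $t\le m$, the $E^2$-term only depends on $\pi_*X$ through degree $m$.

In the first case, the $E^2$-term is therefore the divided power coalgebra on $sE$ for $t\le m$. It is even, so there are no differentials in our range. The leading term of a primitive is primitive, hence lies in $sE$. Conversely, $sE$ consists of primitives.

In the second case, the $E^2$-term is the exterior algebra on $sE$ for $t\le m$. Its generators lie in filtration $1$, so again there are no differentials in our range. The squares and graded commutators of elements of $sE$ vanish in the associated graded, so they lie in filtration $1$. They have positive even degree, and filtration $1$ is zero in these degrees.
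\end{proof}

We will also use the following observation. If a map of connected coalgebras is injective in degrees $<t$, then its kernel in degree $t$ consists of primitives.

\subsection{Comparison with the Bott sequence}
\begin{proof}[Proof of Theorem~\ref{thm:bar}]
Iterating the bar construction on $f$ gives maps
\[
BX\to\Fp[\BU],\qquad B^2X\to\Fp[\SU],\qquad B^3X\to\Fp[\BSU]
\]
of $E_4$-, $E_3$-, and $E_2$-algebras, respectively. They are compatible with $s$, so they kill $sD$, $s^2D$, and $s^3D$. Let $E$ be the span of the classes $e_i$.

\medskip\noindent\textit{Step 1. Through degree $d+3$, the ring $\pi_*BX$ is polynomial on $E'\oplus sD$, for a space $E'$ that maps injectively to the indecomposables of $H_*(\BU)$.}

We work in degrees $\le d+3$. By Lemma~\ref{lemma:bar}(1), $\pi_*BX$ is even, with primitives $sE\oplus sD$, and $s$ is injective on $E\oplus D$. Consider the map of Hopf algebras
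\[
g\colon\pi_*BX\longrightarrow H_*(\BU)\longrightarrow L,
\]
with $L$ as in Proposition~\ref{prop:hopf}. Since $f_*(e_i)$ is indecomposable, Lemma~\ref{lemma:bar}(1) for $\Fp[U]$ shows that $se_i$ maps to a non-zero primitive of degree $2i+2$ in $H_*(\BU)$. As $i\in J$, this remains non-zero in $L$. So $g$ is injective on $sE$, while it kills $sD$, which is concentrated in degree $d+2$. By the above observation, the kernel of $g$ in our range is exactly $sD$.

By Lemma~\ref{lemma:bar}(1) again, $\pi_*BX$ has the dimensions of the polynomial algebra on $sE\oplus sD$. In our range, these are the dimensions of $L\oplus sD$. So $g$ is surjective there. Let $E'\subset\pi_*BX$ be the span of lifts of the polynomial generators of $L$ in degrees $\le d+2$. Then $\pi_*BX$ is polynomial on $E'\oplus sD$ through degree $d+3$. The space $E'$ maps injectively to the indecomposables of $L$, hence also to those of $H_*(\BU)$. This completes Step~1 and proves (1).

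\medskip\noindent\textit{Step 2. Through degree $d+4$, the ring $\pi_*B^2X$ is exterior on $sE'\oplus s^2D$, and $sE'$ maps injectively to the indecomposables of $H_*(\SU)$.}

Apply Lemma~\ref{lemma:bar}(2) to $BX$ and to $\Fp[\BU]$, and recall that $s$ kills decomposables.

\medskip\noindent\textit{Step 3. Through degree $d+5$, the ring $\pi_*B^3X$ is polynomial on $E''\oplus s^3D$ for some space $E''$.}

We work in degrees $\le d+5$. By Step~2 and Lemma~\ref{lemma:bar}(1), $\pi_*B^3X$ is even, with primitives $s^2E'\oplus s^3D$, and $s^3$ is injective on $D$. By the same lemma for $\Fp[\SU]$, the map $g'\colon\pi_*B^3X\to H_*(\BSU)$ is injective on $s^2E'$. It kills $s^3D$, which is concentrated in degree $d+4$. So its kernel in our range is exactly $s^3D$.

As $B^3X$ is an $E_2$-algebra, $g'$ is a map of commutative Hopf algebras. Its image is therefore polynomial by Proposition~\ref{prop:hopf}(2). We let $E''$ be the span of lifts of the polynomial generators of the image in degrees $\le d+4$. This completes Step~3 and proves (2).

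\medskip\noindent\textit{Step 4. The last two bar constructions.}

We apply Lemma~\ref{lemma:bar}(2) to the $E_2$-algebra $B^3X$. It shows that $\pi_*B^4X$ is exterior on $sE''\oplus s^4D$ through degree $d+6$, and that $s^4$ is injective on $D$. We then apply Lemma~\ref{lemma:bar}(1) to the $E_1$-algebra $B^4X$. It shows that $\pi_*B^5X$ is even through degree $d+7$, and that $s^5$ is injective on $D$. As $d$ is even, this proves (3).
\end{proof}

\begin{rk}
The Thom isomorphism only provides a map to $\Fp[\SU]$, and it is essential to compose it with $\SU\to U$. Otherwise Step~3 would take place in the homology of $\BU\langle6\rangle$, which is not polynomial. The price for this is that we need injectivity on the indecomposables of $H_*(\BU)$ in Step~1. It holds because the degrees $2p^j$ that are missing from $sE$ account for exactly one of Husemoller's tensor factors.
\end{rk}

\end{document}
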